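\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\GG}{\mathbf{G}}
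\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\title[Frobenius--Seshadri constants and complete flag varieties]
{Frobenius--Seshadri constants and\\a characterization of complete flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a normal projective variety in characteristic $p>0$, the Frobenius--Seshadri
constant of the anticanonical divisor is at most $2$. For odd $p$, we show that
a value greater than $2p/(p+1)$ at one smooth point forces the variety to be a
smooth Fano variety, all of whose contractions are smooth. If its odd Betti
numbers vanish, then it is a complete flag variety $G/B$. Under the same
condition on Betti numbers, we prove in every characteristic a converse to the
theorem of Andersen and Haboush: only complete flag varieties carry a line
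bundle whose Frobenius pushforward is trivial.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically
closed field $k$ of characteristic $p>0$, and let $x\in X$ be a smooth closed
point. Musta\c{t}\u{a} and Schwede \cite{MS14} measure the positivity of a
divisor $D$ at $x$ by the \textsl{Frobenius--Seshadri constant}
\[
  \varepsilon_F(D;x)\coloneqq\sup\biggl\{\frac{p^e-1}{m}\biggm\vert
  H^0\bigl(X,\cO_X(mD)\bigr)\longrightarrow
  \cO_X(mD)\otimes\cO_X/\fm_x^{[p^e]}\ \text{is surjective}\biggr\}.
\]
The ordinary Seshadri constant $\varepsilon(D;x)$ has a similar description
using ordinary powers of $\fm_x$.

The extremal case for $\varepsilon(-K_X;x)$ is projective space. Bauer and
Szemberg \cite{BS09} proved in characteristic zero that a smooth Fano variety
with $\varepsilon(-K_X;x)\ge n+1$ is $\PP^n$. Murayama \cite{Mur18} obtained
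this in positive characteristic, using Frobenius--Seshadri constants as a tool.
Liu and Zhuang \cite{LZ18,Zhu17} then allowed singularities and weakened the
hypothesis to $\varepsilon(-K_X;x)>n$.

We study the extremal problem for $\varepsilon_F(-K_X;x)$ itself. Projective
space has $\varepsilon_F(-K_X;x)=1+1/n$, and is not extremal for $n\ge2$. The
answer involves all semisimple groups instead. By a \textsl{complete flag
variety} we mean a quotient $G/B$, where $G$ is semisimple and $B$ is a
(reduced) Borel subgroup. We write $b_i(X)$ for the $\ell$-adic Betti numbers
of $X$, where $\ell\ne p$.

\begin{mainthm}\label{thm:A}
Let $X$ be a normal projective variety in characteristic $p>0$, and let
$x\in X$ be a smooth closed point. Then $\varepsilon_F(-K_X;x)\le2$. If $p$ is
odd, or if $K_X$ is divisible by $2$ in $\Cl(X)$, then the following are
equivalent:
\begin{enumerate}[label=$(\roman*)$]
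\item $\varepsilon_F(-K_X;x)>2p/(p+1)$, and $b_i(X)=0$ for all odd $i$;
\item $X$ is a complete flag variety.
\end{enumerate}
On a complete flag variety, $\varepsilon_F(-K_X;x)=2$ at every point.
\end{mainthm}

We assume neither that $X$ is smooth nor that $-K_X$ is ample or
$\QQ$-Cartier, and no group action is given. The threshold $2p/(p+1)$ is
attained by $\PP^3$ when $p=2$, and by $\PP^2$ when $p=3$.

Flag varieties enter through a theorem of Andersen \cite{And80} and Haboush
\cite{Hab80}, on which their proofs of Kempf's vanishing theorem rest. If $N$
is the line bundle on $G/B$ whose sections form the Steinberg module, then the
Frobenius pushforward $F_*N$ is a trivial vector bundle. We deduce Theorem
\ref{thm:A} from the following converse, which holds for all $p$.

\begin{mainthm}\label{thm:B}
Let $X$ be a normal projective variety in characteristic $p>0$ whose odd Betti
numbers vanish. Then $X$ is a complete flag variety if and only if there is a
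reflexive sheaf $N$ of rank one such that $F_*N$ is a trivial vector bundle.
\end{mainthm}

Most of the argument does not use the condition on Betti numbers. What we prove
without it is the following.

\begin{mainthm}\label{thm:C}
Let $X$ be a normal projective variety of dimension $n$ in characteristic
$p>0$, with a reflexive sheaf $N$ of rank one such that $F_*N$ is trivial.
\begin{enumerate}[label=$(\roman*)$]
\item $X$ is a smooth Frobenius split Fano variety with $(-K_X)^n=2^nn!$, and
$\varepsilon_F(-K_X;x)=2$ at every closed point $x$.
\item If $\pi\colon X\to Y$ is a morphism to a projective variety with
$\pi_*\cO_X=\cO_Y$, then both $Y$ and $\pi$ are smooth.
\item We have
\[
  2n-\chi(X,\Omega_X)\le\dim\Aut(X)\le2n+b_2(X),
\]
and equality holds on the right if and only if $X$ is a complete flag variety.
\end{enumerate}
\end{mainthm}

The inequality in Theorem \ref{thm:A}$(i)$ alone produces such a sheaf $N$
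(Proposition \ref{prop:gap}). The odd Betti numbers are needed only to show that
$\chi(X,\Omega_X)\le-b_2(X)$, so that the two bounds in $(iii)$ meet. They
vanish automatically when $n\le3$ (Remark \ref{rem:low}). We have not been able
to remove this hypothesis in general, nor the divisibility hypothesis in
Theorem \ref{thm:A} when $p=2$.

\begin{question*}
If $F_*N$ is trivial for a line bundle $N$ on a projective variety $X$, do the
odd Betti numbers of $X$ vanish?
\end{question*}

The main difficulty is to construct the group $G$. We do this in three steps.
First, the triviality of $F_*N$ forces the even Chern characters of $T_X$ to
vanish numerically. This gives the identity
\[
  \chi(X,T_X)+\chi(X,\Omega_X)=2n,
\]
and hence the lower bound on $\dim\Aut(X)$. Second, we encode the equations of
$X$ by a point in an affine variety with an action of a projective linear group.
We show that every point in the closure of its orbit again defines a
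\emph{smooth} variety with the same property. A closed orbit then gives a
specialization with a large reductive group of automorphisms. Third, the space
$H^0(X,N)$ is identified with the Frobenius jets at every point. The weights of
a torus on the tangent spaces at its fixed points therefore agree up to sign.
This bounds the number of roots and the rank, and in the case of equality
identifies the variety with $G/B$.

\subsection*{Outline}
In \S\ref{s:prelim} we prove the bound $\varepsilon_F(-K_X;x)\le2$, and pass from
a large Frobenius--Seshadri constant to a trivial Frobenius pushforward. In
\S\ref{s:steinberg} we prove the first two parts of Theorem \ref{thm:C}, and in
\S\ref{s:aut} the third. Theorems \ref{thm:A} and \ref{thm:B} are proved in
\S\ref{s:flag}, after a comparison with earlier characterizations.

\subsection*{Notation}
Varieties are integral and defined over $k$, and $X$ has dimension $n\ge1$.
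Points are closed points. We write $F$ for the absolute Frobenius morphism, and
put
\[
  d_e\coloneqq 1+p+\cdots+p^{e-1}.
\]
For a subspace $W$ of a $k$-algebra, $W^{[p]}$ is the subspace of $p$th powers
of elements of $W$. Divisors are Weil divisors. The degree of a divisor or of a
reflexive sheaf is taken with respect to a fixed ample divisor.

\section{Definitions and preliminaries}\label{s:prelim}
Throughout this section, $X$ is a normal projective variety and $x\in X$ is a
smooth point.

\begin{definition}
A divisor $D$ \textsl{separates $p^e$-Frobenius jets at $x$} if the map
\[
  H^0\bigl(X,\cO_X(D)\bigr)\longrightarrow\cO_X(D)\otimes\cO_X/\fm_x^{[p^e]}
\]
is surjective. We let $\varepsilon_F(D;x)$ be the supremum of $(p^e-1)/m$ over
all $m,e\ge1$ such that $mD$ separates $p^e$-Frobenius jets at $x$. It is zero
if there are no such pairs.
\end{definition}

For ample Cartier divisors, this is the constant of \cite{MS14}. By Nakayama's
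lemma, $D$ separates $p^e$-Frobenius jets at $x$ exactly when $F^e_*\cO_X(D)$ is
globally generated at $x$.

\subsection{Separation of Frobenius jets}
We need two standard facts without an ampleness assumption.

\begin{lemma}[cf.\ {\cite[Lem.\ 2.5]{MS14}}]\label{lem:jets}
Suppose $mD$ separates $p^e$-Frobenius jets at $x$, where $m,e\ge1$.
\begin{enumerate}[label=$(\roman*)$]
\item For every $r\ge1$, the divisor $m\frac{p^{re}-1}{p^e-1}D$ separates
$p^{re}$-Frobenius jets at $x$.
\item The sheaf $\cO_X(jD)$ is globally generated at $x$ for all $j\gg0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $R=\cO_{X,x}$, and let $q,q'$ be powers of $p$. If elements $s_a$ generate
$R$ over $R^q$, and elements $t_b$ generate $R$ over $R^{q'}$, then the products
$s_at_b^q$ generate $R$ over $R^{qq'}$. This gives $(i)$ by induction on $r$.

For $(ii)$, let $\Gamma$ be the normalized graph of the rational map defined by
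$|mD|$, with projections $\mu\colon\Gamma\to X$ and $\psi\colon\Gamma\to\PP$.
Since $\fm_x^{[p^e]}\subseteq\fm_x^2$, the map $\mu$ is an isomorphism over $x$,
and $\psi$ is unramified at $x$. By Zariski's main theorem, the first map in the
Stein factorization of $\psi$ is an isomorphism near $x$. Thus, for every
coherent sheaf $\mathscr G$ on $\Gamma$, the sheaf
$\mathscr G\otimes\psi^*\cO(j)$ is globally generated at $x$ for $j\gg0$. Take
$\mathscr G=\mu^*\cO_X(iD)$ for $0\le i<m$. Since $\mu$ is an isomorphism in
codimension one on $X$, the resulting sections give sections of the reflexive
sheaf $\cO_X((i+jm)D)$.
\end{proof}

\subsection{The anticanonical divisor}
The following formula is well known; compare \cite{Kur06}.

\begin{lemma}\label{lem:c1}
For $q=p^e$ and every divisor $D$, we have
\[
  2c_1\bigl(F^e_*\cO_X(D)\bigr)=q^{n-1}\bigl(2D+(q-1)K_X\bigr)
  \quad\text{in }\Cl(X).
\]
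\end{lemma}
\begin{proof}
We may work on the smooth locus. For a prime divisor $P$, the sheaf
$F^e_*\cO_P$ has rank $q^{n-1}$ on $P$. Hence
$c_1(F^e_*\cO_X(D))-c_1(F^e_*\cO_X(D'))=q^{n-1}(D-D')$ for all $D'$. When
$D'=(1-q)K_X-D$, these two pushforwards are dual to each other, by duality for
the finite morphism $F^e$. The formula follows.
\end{proof}

\begin{proposition}\label{prop:bound}
We have $\varepsilon_F(-K_X;x)\le2$.
\end{proposition}
\begin{proof}
Suppose $-mK_X$ separates $p^e$-Frobenius jets at $x$, where $m,e\ge1$. Then
$\deg(-K_X)>0$, since $h^0(X,\cO_X(-mK_X))\ge2$. The sheaf $F^e_*\cO_X(-mK_X)$
is generically globally generated, so its degree is non-negative. Lemma
\ref{lem:c1} gives $2m\ge p^e-1$.
\end{proof}

The first half of the next proof is the trace map argument of
\cite[Thm.\ 3.1]{MS14} and \cite[Thm.\ C]{Mur18}, applied to the ideal
$\fm_x^{[p]}$.

\begin{proposition}\label{prop:gap}
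Suppose $\varepsilon_F(-K_X;x)>2p/(p+1)$. If $p$ is odd, put
$D=\frac{1-p}{2}K_X$. If $p=2$, assume there is a divisor $D$ with
$2D\sim-K_X$. Then $F_*\cO_X(D)\simeq\cO_X^{\oplus p^n}$.
\end{proposition}
\begin{proof}
Choose $m,e\ge1$ such that $-mK_X$ separates $p^e$-Frobenius jets at $x$ and
$(p^e-1)/m>2p/(p+1)$. For $r\ge2$, put $q=p^{re-1}$. Then
\[
  D'\coloneqq qD+(1-q)K_X\sim-\Bigl(\frac{q(p+1)}{2}-1\Bigr)K_X,
\]
and our choice of $m$ and $e$ gives
\[
  \frac{q(p+1)}{2}-1-m\,\frac{pq-1}{p^e-1}\longrightarrow\infty
  \quad\text{as }r\longrightarrow\infty.
\]
By Lemma \ref{lem:jets}, for $r\gg0$ the divisor $D'$ is the sum of a divisor
separating $pq$-Frobenius jets at $x$ and a divisor globally generated at $x$.
Thus $D'$ separates $pq$-Frobenius jets at $x$.

On the smooth locus, the trace of Frobenius \cite[\S1.3]{BK05} gives a surjection
$F^{re-1}_*\cO_X(D')\to\cO_X(D)$. It extends to a map on $X$ by reflexivity. By
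$\cO_X$-linearity, it sends $\fm_x^{[pq]}\cO_X(D')$ into $\fm_x^{[p]}\cO_X(D)$.
Therefore $D$ separates $p$-Frobenius jets at $x$.

We can now choose a map $\cO_X^{\oplus p^n}\to F_*\cO_X(D)$ that is an
isomorphism at $x$. By Lemma \ref{lem:c1}, its determinant vanishes on an
effective divisor of degree zero. The map is therefore an isomorphism in
codimension one. Since both sheaves are reflexive, it is an isomorphism.
\end{proof}

\section{Varieties with a trivial Frobenius pushforward}\label{s:steinberg}
\begin{definition}
A \textsl{Steinberg pair} $(X,N)$ consists of a normal projective variety $X$ and
a reflexive sheaf $N$ of rank one such that $F_*N\simeq\cO_X^{\oplus p^n}$.
\end{definition}

The name refers to the following example.

\begin{theorem}[{\cite{And80,Hab80}; see \cite[II.3.19]{Jan03}}]\label{thm:AH}
Let $X$ be a complete flag variety, and let $N$ be the line bundle with
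$N^2\simeq\omega_X^{1-p}$. Then $F_*N$ is trivial.
\end{theorem}

All of our smoothness statements come from an extension of Kunz's theorem to
modules.

\begin{theorem}[{\cite[Thm.\ 1.1]{AHIY12}}]\label{thm:kunz}
Let $R$ be a noetherian local ring of characteristic $p$. If $F_*M$ has finite
flat dimension for some non-zero finitely generated $R$-module $M$, then $R$ is
regular.
\end{theorem}

\subsection{Basic properties}
The next proposition contains Theorem \ref{thm:C}$(i)$.

\begin{proposition}\label{prop:basic}
Let $(X,N)$ be a Steinberg pair, and put $V=H^0(X,N)$.
\begin{enumerate}[label=$(\roman*)$]
\item $X$ is smooth and Frobenius split, and for every $x\in X$ the restriction
map
\begin{equation}\label{eq:jets}
  V\longrightarrow N\otimes\cO_X/\fm_x^{[p]}
\end{equation}
is an isomorphism.
\item The bundle $F^e_*(N^{d_e})$ is trivial for every $e\ge1$.
\item $N$ is very ample, and $\chi(X,N^t)=((p-1)t+1)^n$.
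\item We have $c_1(N)\sim_\QQ\frac{1-p}{2}K_X$. In particular, $X$ is Fano and
$(-K_X)^n=2^nn!$.
\item We have $H^i(X,\cO_X)=0$ for all $i>0$.
\item We have $\varepsilon_F(-K_X;x)=2$ for every $x\in X$.
\end{enumerate}
\end{proposition}
\begin{proof}
Theorem \ref{thm:kunz} shows that $X$ is smooth, so $N$ is a line bundle. Let
$s_1,\ldots,s_{p^n}$ be global sections trivializing $F_*N$. They form a basis of
$V$ and of each fiber of $F_*N$, which gives \eqref{eq:jets}. The composition
$\cO_X\to F_*\cO_X\to F_*N$ sending $1$ to $s_1$ splits, so $X$ is Frobenius
split. This proves $(i)$.

For every vector bundle $E$, the projection formula gives
\begin{equation}\label{eq:proj}
  F_*(N\otimes F^*E)\simeq E^{\oplus p^n}.
\end{equation}
Since $d_{e+1}=1+pd_e$, assertion $(ii)$ follows by induction. When $E=M$ is a
line bundle, \eqref{eq:proj} says on global sections that
\begin{equation}\label{eq:mult}
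  H^0(X,M)^{\oplus p^n}\longrightarrow H^0(X,N\otimes M^p),\qquad
  (t_a)\longmapsto\sum_as_at_a^p,
\end{equation}
is bijective. Hence $\Sym^{d_e}V\to H^0(X,N^{d_e})$ is surjective for all $e$.

By \eqref{eq:jets}, the line bundle $N$ defines an unramified morphism, so it is
ample. For $e\gg0$ the bundle $N^{d_e}$ is very ample, and the surjectivity just
proved shows that $N$ is very ample too. We have
$h^0(X,N^{d_e})=p^{ne}=((p-1)d_e+1)^n$ for all $e$, which determines the Hilbert
polynomial. This proves $(iii)$, and $(iv)$ follows from it and Lemma
\ref{lem:c1}. By $(ii)$, the group $H^i(X,\cO_X)$ is a summand of
$H^i(X,N^{d_e})$, so $(v)$ follows from Serre vanishing.

Finally, $N^2\otimes\omega_X^{p-1}$ is a torsion line bundle by $(iv)$. The line
bundles $\omega_X^{-\lceil(p^e-1)/2\rceil}\otimes N^{-d_e}$ therefore lie in a
finite set as $e$ varies. Choose $c$ such that they all become globally generated
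after tensoring with $\omega_X^{-c}$. By $(ii)$, the divisor
$-(\lceil(p^e-1)/2\rceil+c)K_X$ separates $p^e$-Frobenius jets at every point.
Letting $e\to\infty$ and using Proposition \ref{prop:bound} proves $(vi)$.
\end{proof}

\subsection{Smoothness of contractions}
We will apply the following criterion both to fibers and to degenerations.

\begin{lemma}\label{lem:criterion}
Let $Z$ be a projective scheme over $k$ with an ample line bundle $N$ such that
$\chi(Z,N^t)=((p-1)t+1)^c$. If $F_*N$ is generated by $p^c$ global sections, then
these sections trivialize $F_*N$, and $Z$ is smooth.
\end{lemma}
\begin{proof}
We have
\[
  \chi(Z,F_*N\otimes N^t)=\chi(Z,N^{1+pt})=p^c\,\chi(Z,N^t).
\]
The kernel of the surjection $\cO_Z^{\oplus p^c}\to F_*N$ thus has Hilbert
polynomial zero, so it vanishes. Now apply Theorem \ref{thm:kunz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}$(ii)$]
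Put $M_e=\pi_*(N^{d_e})$ and $c=n-\dim Y$. Frobenius commutes with $\pi$, so
$F^e_*M_e\simeq\cO_Y^{\oplus p^{ne}}$. By Theorem \ref{thm:kunz}, $Y$ is smooth.
Since $F^e_*$ preserves depth, $M_e$ is locally free, and its rank is $p^{ce}$.

For $s\in V$, the open set $X_s=\{s\ne0\}$ is affine, and $\pi_*\cO_{X_s}$ is the
direct limit of the $M_e$ under multiplication by powers of $s$. Thus $\pi$ is
flat. A fiber $Z=\pi^{-1}(y)$ then satisfies $\chi(Z,N^{d_e})=p^{ce}$ for
$e\gg0$, so its Hilbert polynomial is $((p-1)t+1)^c$. The image of $V$ in
$H^0(Z,N|_Z)$ generates $F_*(N|_Z)$. This image has dimension at most $p^c$,
because the restriction map factors through $M_1\otimes k(y)$. Hence $Z$ is
smooth by Lemma \ref{lem:criterion}.
\end{proof}

\section{Automorphism groups}\label{s:aut}
We now prove Theorem \ref{thm:C}$(iii)$, following the three steps described in
\S\ref{s:intro}.

\subsection{The lower bound}
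We use Kodaira--Akizuki--Nakano vanishing for Frobenius split varieties. These
varieties lift modulo $p^2$, so for $p\ge n$ the statement follows from the
theorem of Deligne and Illusie \cite{DI87}. The general case is due to Petrov.

\begin{theorem}[\cite{Pet25}]\label{thm:KAN}
Let $X$ be a smooth projective Frobenius split variety of dimension $n$, and let
$L$ be an ample line bundle. Then $H^j(X,\Omega_X^i\otimes L)=0$ for $i+j>n$.
\end{theorem}

\begin{proposition}\label{prop:lower}
Let $(X,N)$ be a Steinberg pair. Then $H^j(X,T_X)=0$ for $j\ge2$, and
\[
  \dim\Aut(X)\ge\chi(X,T_X)=2n-\chi(X,\Omega_X).
\]
\end{proposition}
\begin{proof}
The vanishing follows from Theorem \ref{thm:KAN}, since
$T_X\simeq\Omega_X^{n-1}\otimes\omega_X^{-1}$. The scheme $\Aut(X)$ is open in
$\operatorname{Hom}(X,X)$. Its dimension at the identity is therefore at least
$h^0(X,T_X)-h^1(X,T_X)=\chi(X,T_X)$, by \cite[Thm.\ I.2.17]{Kol96}.

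It remains to compute this number. In the rational Chow ring, write
$\td(X)=e^{c_1/2}\hat A$, where $c_1=c_1(T_X)$. For a vector bundle $E$, let $a_i$
be the component of codimension $i$ of $\ch(E)e^{c_1/2}$. Since
$c_1(N)=\frac{p-1}{2}c_1$ and $\ch_i(F^*E)=p^i\ch_i(E)$, the Riemann--Roch theorem
gives
\[
  \chi(X,E)=\sum_i\int_Xa_i\hat A_{n-i},\qquad
  \chi(X,N\otimes F^*E)=\sum_ip^i\int_Xa_i\hat A_{n-i}.
\]
By \eqref{eq:proj}, the second number is $p^n$ times the first. The classes
$\ch(E)e^{c_1/2}$ span the rational Chow ring. Hence
$(p^i-p^n)\int_Xa\hat A_{n-i}=0$ for every class $a$ of codimension $i$. In other
words, $\hat A-1$ is numerically trivial. Numerically trivial classes form a
graded ideal, so
\[
  \log\hat A=-\sum_{j\ge1}\frac{B_{2j}}{2j}\ch_{2j}(T_X)
\]
is numerically trivial as well. The Bernoulli numbers $B_{2j}$ are non-zero, so
$\ch_{2j}(T_X)\equiv0$ for all $j\ge1$. Consequently
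$\ch(T_X)+\ch(\Omega_X)\equiv2n$, and
\[
  \chi(X,T_X)+\chi(X,\Omega_X)=2n\,\chi(X,\cO_X)=2n.\qedhere
\]
\end{proof}

\subsection{Specialization to a reductive group}
The automorphisms found above could a priori all be unipotent. The next result
deals with this possibility. We write $\PP(V)=\Proj(\Sym V)$.

\begin{proposition}\label{prop:degen}
Let $(X,N)$ be a Steinberg pair, and put $V=H^0(X,N)$. Then there are a Steinberg
pair $(X_0,N_0)$, embedded in $\PP(V)$ by the complete linear system $|N_0|$, and a
connected reductive subgroup $G\subseteq\PGL(V)$ preserving $X_0$, such that:
\begin{enumerate}[label=$(\roman*)$]
\item $X$ and $X_0$ are fibers of a smooth projective morphism over a variety;
\item $\dim\Aut(X)\le\dim G$, and if equality holds then $X\simeq X_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $S=\Sym V$, and consider the $\GL(V)$-stable subspace
\[
  U=V\cdot V^{[p]}\subseteq S_{p+1}.
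\]
The subspaces of $S_{p+1}$ complementary to $U$ form an affine open subset
$\mathscr A$ of a Grassmannian, and $\PGL(V)$ acts on $\mathscr A$. By
\eqref{eq:mult} for $M=N$, the map $U\to H^0(X,N^{p+1})$ is bijective. The space
$W_X$ of forms of degree $p+1$ vanishing on $X\subseteq\PP(V)$ is therefore a
point of $\mathscr A$.

For $W\in\mathscr A$, put $R(W)=S/(W)$ and $X_W=\Proj R(W)$. We claim that
\begin{equation}\label{eq:digits}
  R(W)_{1+pj}=V\cdot R(W)_j^{[p]}\qquad\text{for all }j\ge0.
\end{equation}
This is clear for $j=0$, and holds for $j=1$ because $W+U=S_{p+1}$. Writing
$R=R(W)$, the inductive step is
\[
  R_{1+p(j+1)}=R_p\cdot V\cdot R_j^{[p]}=R_{1+p}\cdot R_j^{[p]}
  =V\cdot R_1^{[p]}\cdot R_j^{[p]}=V\cdot R_{j+1}^{[p]}.
\]
Two things follow from \eqref{eq:digits}. The sheaf $F_*\cO_{X_W}(1)$ is generated
by the $p^n$-dimensional space $V$, and
\begin{equation}\label{eq:dim}
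  \dim R(W)_{d_e}\le p^{ne}\qquad\text{for all }e\ge1.
\end{equation}

For $W=W_X$, the space $R(W)_{d_e}$ surjects onto $H^0(X,N^{d_e})$, which has
dimension $p^{ne}$. So equality holds in \eqref{eq:dim}, and $(W_X)$ agrees with
the ideal of $X$ in infinitely many degrees. Hence $X_{W_X}=X$.

Let $Q\subseteq\mathscr A$ be the closure of the orbit of $W_X$, with its reduced
structure. The function $W\mapsto\dim R(W)_{d_e}$ is upper semicontinuous, so
equality holds in \eqref{eq:dim} for every $W\in Q$. Thus all the schemes $X_W$
with $W\in Q$ have Hilbert polynomial $((p-1)t+1)^n$, and they form a flat family
over $Q$. By Lemma \ref{lem:criterion}, each $X_W$ is smooth, and a basis of $V$
trivializes $F_*\cO_{X_W}(1)$. The family is smooth and projective and has a
connected fiber, so all its fibers are connected. They are therefore Steinberg
pairs, with $V=H^0(X_W,\cO_{X_W}(1))$.

Choose $W_0$ in a closed orbit of $Q$, and put $X_0=X_{W_0}$. Let $G$ be the
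identity component of the reduced stabilizer of $W_0$. The orbit of $W_0$ is
affine, and so is its finite cover $\PGL(V)/G$. A closed subgroup of a reductive
group with affine coset space has reductive identity component \cite{Ric77}.
Hence $G$ is reductive.

Since $H^1(X,\cO_X)=0$, the group $\Aut(X)^\circ_{\mathrm{red}}$ preserves the class
of $N$. It thus acts faithfully on $\PP(V)$ and fixes $W_X$, so
\[
  \dim\Aut(X)\le\dim\operatorname{Stab}(W_X)\le\dim\operatorname{Stab}(W_0)=\dim G.
\]
The second inequality is strict unless $W_0$ lies in the orbit of $W_X$.
\end{proof}

\subsection{The upper bound}
In this subsection, $(X,N)$ is a Steinberg pair, $V=H^0(X,N)$, and
$G\subseteq\PGL(V)$ is a connected reductive subgroup preserving $X$. Fix a maximal
torus $T\subseteq G$, of dimension $r$. For a root $\beta$, we denote by $U_\beta$
the root subgroup, and by $e_\beta$ a generator of its Lie algebra.

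The preimages of $G$ and $T$ in $\GL(V)$ act on $N$. We use them when speaking of
weights on $V$ or on the fibers of $N$. Tangent weights are counted with
multiplicity, including the weight zero.

\begin{lemma}\label{lem:weights}
The $T$-weights on $T_yX$, taken up to sign, are independent of the fixed point
$y\in X^T$. They span the rational character space of $T$. For every root $\beta$,
one of them is a non-zero multiple of $\beta$.
\end{lemma}
\begin{proof}
Let $w_1,\ldots,w_n$ be the weights on $\fm_y/\fm_y^2$, and let $\lambda_y$ be the
weight on the fiber of $N$ at $y$. The isomorphism \eqref{eq:jets} is equivariant,
so the character of $V$ is
\begin{equation}\label{eq:char}
  e^{\lambda_y}\prod_{i=1}^n\bigl(1+e^{w_i}+\cdots+e^{(p-1)w_i}\bigr).
\end{equation}
Fix a primitive character $w$, and put $t=e^w$. Let $\Sigma_y$ be the multiset of
integers $a>0$ that occur in an equation $w_i=\pm aw$. By unique factorization in
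the ring of Laurent polynomials, \eqref{eq:char} determines
\[
  \prod_{a\in\Sigma_y}\frac{t^{pa}-1}{t^a-1}.
\]
If $\Sigma_y$ is non-empty, the largest order of a root of unity at which this
polynomial vanishes is $p\cdot\max\Sigma_y$. Removing the corresponding factor and
repeating, we recover $\Sigma_y$. This proves the first assertion.

The second assertion also follows from \eqref{eq:char}. Indeed, since
$T\subseteq\PGL(V)$, the differences of the weights of $V$ span the rational
character space.

Now let $\beta$ be a root. Suppose $U_\beta$ does not fix some $y\in X^T$. The
stabilizer of $y$ in $U_\beta\simeq\GG_a$ is then a finite $T$-stable subgroup
scheme, so it is $\alpha_{p^m}$ for some $m\ge0$. The orbit is a smooth locally
closed curve, and we conclude:
\begin{equation}\label{eq:orbit}
  \text{$p^m\beta$ is a weight of $T_yX$, and the vector field $e_\beta$ vanishes
  at $y$ if and only if $m>0$.}
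\end{equation}
The same applies to $-\beta$. So if the last assertion fails, then the group
generated by $U_\beta$ and $U_{-\beta}$ fixes $X^T$ pointwise. This group has no
non-trivial characters, so $\langle\lambda_y,\beta^\vee\rangle=0$ for all
$y\in X^T$. The source and the sink of the $\GG_m$-action defined by $\beta^\vee$
are $T$-stable, so each contains a point of $X^T$. At one of these points all
$\langle w_i,\beta^\vee\rangle$ are non-negative, and at the other they are all
non-positive. By \eqref{eq:char}, the coroot $\beta^\vee$ acts trivially on $V$,
which is absurd.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\dim G\le2n+b_2(X)$. If equality holds, then $X\simeq G/B$ for a Borel
subgroup $B\subseteq G$.
\end{proposition}
\begin{proof}
\textit{Step 1: The inequality.}
Consider the lines in the rational character space spanned by the non-zero
tangent weights at a fixed point. The \textsl{multiplicity} of such a line is the
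number of tangent weights on it. By Lemma \ref{lem:weights}, neither the lines nor
their multiplicities depend on the fixed point.

Let $\nu$ be the number of positive roots of $G$. Distinct positive roots span
distinct lines, and these lines all occur. The multiplicities add up to at most
$n$. Therefore $\delta\coloneqq n-\nu$ is non-negative, and at most $\delta$ lines
have multiplicity greater than one.

The lines define an arrangement of hyperplanes in the real cocharacter space. Fix
a chamber, and a cocharacter $\gamma$ in it. Every component of $X^\gamma$ contains
a $T$-fixed point, at which $X^\gamma$ and $X^T$ have the same tangent space. Both
are smooth, so $X^\gamma=X^T$. By \cite{BB73}, the variety $X$ is a disjoint union
of locally closed strata $X_Y^+$, indexed by the components $Y$ of $X^T$. The
stratum $X_Y^+$ is a bundle of affine spaces over $Y$. Its codimension is the
number of tangent weights along $Y$ that are negative on $\gamma$. We call the
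component with open stratum the \textsl{source} of the chamber.

Since the weights span, the chamber has at least $r$ walls. At least $r-\delta$ of
them come from lines of multiplicity one. Cross such a wall, and take the source of
the adjacent chamber. Exactly one of its tangent weights is negative on $\gamma$,
namely the weight defining the wall. Different walls thus give different
components, and we obtain at least $r-\delta$ strata of codimension one.

The closures of these strata are linearly independent modulo numerical
equivalence. Indeed, since $H^1(X,\cO_X)=0$, a multiple of any relation among them
is the divisor of a rational function. This function is a unit on the open
stratum. It is constant, because that stratum is a bundle of affine spaces over a
connected projective variety. Hence $r-\delta\le b_2(X)$, and
\[
  \dim G=2\nu+r\le2n+b_2(X)-\delta.
\]

\textit{Step 2: Transitivity.}
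Assume from now on that $\dim G=2n+b_2(X)$. Then $\delta=0$. At every fixed point
there is exactly one tangent weight on each root line, and there are no other
weights. Write these weights as $\pm c_\beta\beta$, where $c_\beta=c_{-\beta}>0$ is
independent of the fixed point.

Let $B\supseteq T$ be any Borel subgroup, and let $y\in X$ be a point fixed by $B$.
If the reduced stabilizer of $y$ were larger than $B$, it would contain a
representative of a simple reflection $s_\beta$. The tangent weights at $y$ would
then be invariant under $s_\beta$. This is impossible, as there is only one of them
on the line through $\beta$. Thus the orbit of $y$ is closed of dimension $\nu=n$,
and the orbit map $G/B\to X$ is bijective.

\textit{Step 3: Separability.}
Put $\Psi=\{\beta\mid c_\beta>1\}$, so that $\Psi=-\Psi$. Let $B'\supseteq T$ be a
Borel subgroup, and let $y'$ be its fixed point. By Step 2 and \eqref{eq:orbit},
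the isotropy Lie algebra at $y'$ is
\begin{equation}\label{eq:isotropy}
  \fp_{y'}=\Lie(B')+\sum_{\beta\in\Psi}k\,e_\beta.
\end{equation}
It is stable under $B'$. We claim that $\Psi$ is empty.

Suppose not, and choose $\beta\in\Psi$ of least height with respect to $B$. Then
$\beta$ is negative. Let $\eta\ne\beta$ be another negative root, parametrize
$U_\eta$ by $t\mapsto u_\eta(t)$, and write
\[
  \Ad\bigl(u_\eta(t)\bigr)e_\beta=e_\beta+\sum_{j\ge1}t^jv_j,
\]
where $v_j$ has weight $\beta+j\eta$. If $v_j\ne0$, then $\beta+j\eta$ is a root. It
is not in $\Psi$, by the choice of $\beta$, and it is linearly independent of
$\eta$. We may therefore choose $B'$ such that $\eta$ is a root of $B'$ and
$\beta+j\eta$ is not. The space $\fp_{y'}$ contains $e_\beta$ and is stable under
$U_\eta$, so it contains $v_j$. This contradicts \eqref{eq:isotropy}.

It follows that $e_\beta$ is invariant under the unipotent radical $U^-$ of the
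Borel subgroup opposite to $B$. The vector field $e_\beta$ vanishes at $y$, hence on
the dense orbit $U^-\cdot y$, hence on $X$. But the zero set of a non-zero element of
$\Lie\PGL(V)$ is a finite union of proper linear subspaces of $\PP(V)$, whereas $X$
is irreducible and spans $\PP(V)$. This contradiction proves the claim.

Thus $\fp_y=\Lie(B)$. The bijection $G/B\to X$ is \'etale, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}$(iii)$]
The left inequality is Proposition \ref{prop:lower}. Take $X_0$ and $G$ as in
Proposition \ref{prop:degen}. Betti numbers are constant in smooth projective
families, so Proposition \ref{prop:upper} gives
\[
  \dim\Aut(X)\le\dim G\le2n+b_2(X_0)=2n+b_2(X).
\]
If the two ends are equal, then $X\simeq X_0\simeq G/B$. This is also the flag
variety of the derived group of $G$. Conversely, let $X$ be the complete flag
variety of an adjoint group of rank $r$. Then $b_2(X)=r$, and this group has
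dimension $2n+r$ and acts faithfully on $X$.
\end{proof}

\section{Characterizations of complete flag varieties}\label{s:flag}
\subsection{Comparison with other results}
Frobenius pushforwards are known to characterize two other classes of varieties.
Achinger \cite{Ach15} showed that a smooth projective variety is toric if and only
if the Frobenius pushforward of every line bundle is a sum of line bundles. Sannai
and Tanaka \cite{ST16} characterized ordinary abelian varieties, among smooth
projective varieties with pseudo-effective canonical class, by the splitting of
$F^e_*\cO_X$ into line bundles. Theorem \ref{thm:B} concerns one sheaf and one
iterate of Frobenius. The use of duality in Proposition \ref{prop:bound} is parallel
to Pande's bound $\alpha_F\le1/2$ for the Frobenius version of Tian's invariant
\cite{Pan23}.

Over the complex numbers, Occhetta, Sol\'a Conde, Watanabe, and Wi\'sniewski
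\cite{OSWW17} proved that a Fano manifold whose elementary contractions are all
smooth $\PP^1$-fibrations is a complete flag variety. In that setting the Cartan
matrix is read off from the given fibrations. Here no fibrations are given, and the
root system comes from the automorphism group.

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}
The condition on Betti numbers is used in the following lemma.

\begin{lemma}\label{lem:hodge}
Let $(X,N)$ be a Steinberg pair. Then $X$ lifts to a smooth projective scheme over
the Witt vectors $W(k)$. If $b_i(X)=0$ for all odd $i$, then
$\chi(X,\Omega_X)\le-b_2(X)$.
\end{lemma}
\begin{proof}
We have $H^2(X,T_X)=0$ by Proposition \ref{prop:lower}, so $X$ lifts formally. The
anticanonical bundle is ample and lifts with $X$, so the formal lift is algebraizable.

Let $X'$ be the geometric generic fiber. It has the same Betti numbers as $X$, and
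$\chi(X',\Omega_{X'})=\chi(X,\Omega_X)$. By semicontinuity, $h^{0,2}(X')=0$. The
Hodge decomposition then gives $h^{1,1}(X')=b_2(X)$. If the odd Betti numbers vanish,
it also gives $h^{1,j}(X')=0$ for even $j$. Therefore
\[
  \chi(X,\Omega_X)=-\sum_{j\ \mathrm{odd}}h^{1,j}(X')\le-b_2(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Complete flag varieties carry such a sheaf by Theorem \ref{thm:AH}. Conversely,
suppose $(X,N)$ is a Steinberg pair whose odd Betti numbers vanish. By Lemma
\ref{lem:hodge} and Theorem \ref{thm:C}$(iii)$,
\[
  2n+b_2(X)\le2n-\chi(X,\Omega_X)\le\dim\Aut(X)\le2n+b_2(X).
\]
Equality holds throughout, so $X$ is a complete flag variety.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The bound is Proposition \ref{prop:bound}. The implication $(i)\Rightarrow(ii)$
follows from Proposition \ref{prop:gap} and Theorem \ref{thm:B}. A complete flag
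variety has no odd cohomology, by the Bruhat decomposition. By Theorem \ref{thm:AH}
and Proposition \ref{prop:basic}$(vi)$, it has $\varepsilon_F(-K_X;x)=2$ at every
point.
\end{proof}

\begin{remark}\label{rem:low}
For $n\le3$, the condition on Betti numbers can be omitted from Theorems
\ref{thm:A} and \ref{thm:B}. Indeed, the variety $X'$ in Lemma \ref{lem:hodge} is
Fano, so $b_1=b_{2n-1}=0$. When $n=3$ it has $(-K_{X'})^3=48$, and every Fano
threefold of this degree in characteristic zero has $b_3=0$, by the classification
of Iskovskikh, Mori, and Mukai \cite[Ch.\ 12]{IP99}.
\end{remark}

\end{document}
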